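# Exact Hausdorff and packing measures of super-Brownian motion in the critical dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the support of planar super-Brownian motion at a fixed time ($d=2$) and the range of four-dimensional super-Brownian motion ($d=4$). For monotone $\psi$, we prove that their packing measure in the gauge $r^d\log(1/r)\,\psi(\log(1/r))$ is zero or infinite according as $\int^\infty\psi(t)\,dt/t$ converges or diverges. This settles the planar case, left unresolved by Le Gall, Perkins and Taylor in 1995, and the critical case missing from Duquesne's theorem on the range. We also compute the constants in the exact Hausdorff measure theorems of Le Gall–Perkins and Le Gall, which are $1/16$ and $1/128$. Both results come from one estimate on solutions of either sign to the associated semilinear equations.

## 1 Introduction

### 1.1 Overview

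The goal of this paper is to determine the exact fractal size of super-Brownian motion in the two cases where it only just fails to have a density. These are the state at a fixed time in dimension two and the total occupation measure in dimension four. In both cases the support has full dimension and zero Lebesgue measure, and its size is decided by iterated logarithms.

The example to keep in mind is the planar Brownian path. Ray [Ra] and Taylor [Ta] found its exact Hausdorff gauge, and Le Gall and Taylor [LGT] showed that its packing measure obeys a zero–infinity integral test. For super-Brownian motion, the critical Hausdorff gauges have been known since the 1990s, with unidentified constants. The packing measure was fully understood only above the critical dimensions.

Our method comes from the work of Berestycki, Hutchcroft and Jego [BHJ] on thick points of four-dimensional branching Brownian motion. They obtain sharp exponential moments from *nonpositive* solutions of $\Delta v=v^2$. On a logarithmic scale these solutions are governed by a Riccati equation, and a uniqueness statement for small solutions, together with Pringsheim's theorem, gives them a probabilistic meaning. We extend this analysis to solutions that change sign, have no rotational symmetry, or solve the parabolic equation. We then apply it at a *typical* point of the support. Our results are the following.

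- Theorem 1.1 gives the integral test for the packing measure in both critical cases.
- Theorem 1.2 identifies the two Hausdorff constants.
- Theorem 1.3 gives the upper and lower envelopes of the mass near a typical point.
- Theorem 3.1, from which the others follow, computes the joint Laplace transform of this mass at several scales, for parameters of either sign and with an explicit error.

### 1.2 Setup

**Super-Brownian motion.** Let $(X_s)_{s\ge0}$ be super-Brownian motion in $\mathbb R^d$ started from $\delta_0$. We normalise it so that $\mathbb E e^{-X_s(f)}=e^{-V(s,0)}$ for bounded $f\ge 0$, where
$$\partial_sV=\tfrac12\Delta V-\tfrac12V^2,\qquad V(0,\cdot)=f.$$
Fix $s_0>0$ and set
$$Y=X_{s_0}\quad\text{if }d=2,\qquad\qquad Y=\int_0^\infty X_s\,ds\quad\text{if }d=4.$$
Let $K$ be the support of $Y$. When $d=4$, this is the range of $X$.

**Fractal measures.** A *gauge* is a positive nondecreasing function $\phi$, defined for small $r>0$, with $\phi(0+)=0$ and $\phi(2r)\le C\phi(r)$. Balls $B(x,r)$ are closed.

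The Hausdorff measure $\mathcal H^\phi(E)$ is the limit as $\delta\to0$ of $\inf\sum\phi(\operatorname{diam}U_i)$, taken over covers of $E$ by sets of diameter at most $\delta$. The packing premeasure of $E$ is the limit of $\sup\sum\phi(2r_i)$, taken over families of disjoint balls centred in $E$ with radii $r_i\le\delta$. The packing measure $\mathcal P^\phi(E)$ is the infimum of the sum of the premeasures over countable covers of $E$.

**Notational convention.** *Throughout, $d\in\{2,4\}$, and every argument applies to both values. Constants $c,C$ may change from line to line.*

### 1.3 The packing measure

**Theorem 1.1 (Integral test).** *Let $\phi(r)=r^d\log(1/r)\,\psi(\log(1/r))$ be a gauge, with $\psi$ nonincreasing. Almost surely on the event $\{K\neq\emptyset\}$,*
$$\mathcal P^\phi(K)=\begin{cases}0&\text{if }\int^\infty\psi(t)\,dt/t<\infty,\\[2pt] \infty&\text{otherwise.}\end{cases}$$

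For example, the gauge $r^d\log(1/r)(\log\log(1/r))^{-\alpha}$ gives measure zero exactly when $\alpha>1$. A nondecreasing $\psi$ gives infinite measure, by comparison with a constant. So no gauge with monotone $\psi$ is an exact packing gauge. We do not treat oscillating $\psi$.

**Context.** Le Gall, Perkins and Taylor [LPT] proved an integral test for the support at a fixed time when $d\ge3$, and obtained incomplete results in the plane. Duquesne [Du] found the exact packing gauge $r^4(\log\log(1/r))^{-3}$ for the range when $d\ge5$. Theorem 1.1 shows that his result has no analogue with monotone $\psi$ when $d=4$. To our knowledge, both critical cases had remained open. The test has the same form as that of [LGT]. Its convergent half is a standard volume argument, and the new content is the divergent half.

### 1.4 The Hausdorff measure

Let
$$h(r)=r^d\log(1/r)\log\log\log(1/r),\qquad c_2=\frac1{16},\qquad c_4=\frac1{128}.$$

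**Theorem 1.2 (Exact constants).** *Almost surely, $Y(E)=c_d\,\mathcal H^h(E\cap K)$ for every Borel set $E$.*

**Context.** Le Gall and Perkins [LGP], for $d=2$, and Le Gall [LG2], for $d=4$, proved this identity with some deterministic constant in $(0,\infty)$ in place of $c_d$. We use their theorems as an input. The value of the constant depends on the exact threshold at which an exponential moment blows up, and this is where nonpositive solutions are needed.

If the nonlinearity is $\frac\gamma2V^2$, the constant becomes $\gamma c_d$. In the plane, both theorems extend to every nonzero finite initial measure by absolute continuity [EP].

### 1.5 The mass near a typical point

**Theorem 1.3 (Envelopes).** *Let $\phi$ be as in Theorem 1.1. Almost surely, the following hold for $Y$-almost every $x$.*

1. *The quantity $\liminf_{r\to0}Y(B(x,r))/\phi(r)$ is infinite if $\int^\infty\psi(t)\,dt/t<\infty$, and is zero otherwise.*
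2. *With $U$ ranging over closed sets containing $x$,*
$$\limsup_{r\to0}\frac{Y(B(x,r))}{h(2r)}=\limsup_{\operatorname{diam}U\to0}\frac{Y(U)}{h(\operatorname{diam}U)}=c_d.$$

**Context.** Seen from a typical point, the density in a ball of radius $e^{-t}$ behaves like the squared norm of a four-dimensional Brownian motion at time $t$ (Remark 3.4). The two parts of Theorem 1.3 thus correspond to the Dvoretzky–Erdős test [DE] and the law of the iterated logarithm.

Exponential limit laws for the local mass in critical dimension appear in [LGM] and, on the lattice, in [BCL]. Exponential moments with a small parameter appear in [LZ]. Such results do not reach the rare deviations needed here. The slow Riccati evolution of small solutions is classical for heat equations with a marginal nonlinearity; see [BKL].

### 1.6 Structure of the paper

- Section 2: we recall standard facts and describe $Y$ as seen from a typical point.
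- Section 3: we construct solutions of either sign and compute the Laplace transform.
- Section 4: we prove Theorem 1.1 and the first part of Theorem 1.3.
- Section 5: we prove the second part of Theorem 1.3 and deduce Theorem 1.2.

## 2 Preliminary observations on typical points

**Standard facts.** Let $\mathbb N_x$ be the excursion measure of super-Brownian motion from $x$. The process $X$ is the sum of the atoms, called *clusters*, of a Poisson process with intensity $\mathbb N_0$. Clusters carry the trajectories of their particles, so particles can be killed on leaving a domain; see [LG3]. We use four facts.

**(F1)** For each $\delta>0$ there is $C$ such that
$$\mathbb P\big(Y(B(x,\varepsilon))>0\big)\le C/\log(1/\varepsilon)$$
for $\delta\le|x|\le1/\delta$ and all small $\varepsilon$. See [LG1] for $d=2$ and [DIP] for $d=4$. In particular, a given point other than the starting point is almost surely outside $K$. The same holds for the contribution of a single cluster.

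**(F2)** The $\mathbb N_x$-measure of the clusters that leave $B(x,r)$ is finite, and equals a constant times $r^{-2}$ [LG3].

**(F3)** The Palm formula [DP, LG3]. Let $W$ be a Brownian motion from $0$. Given $W$, let $(u_i,X^i)$ be a Poisson process with intensity $du\,\mathbb N_{W_u}$. Set $Y^i=X^i_{u_i}$ if $d=2$ and $Y^i=\int_0^\infty X^i_s\,ds$ if $d=4$, and let $\widetilde Z_a=\sum_{u_i\le a}Y^i$. For measurable $F\ge0$,
$$\mathbb E\int Y(dx)\,F\big(Y(x+\cdot)\big)=\int\nu(da)\;\mathbb E\,F\big(\widetilde Z_a+Y'(-W_a+\cdot)\big).$$
Here $Y'$ is an independent copy of $Y$. The measure $\nu$ is $\delta_{s_0}$ if $d=2$ and Lebesgue measure on $(0,\infty)$ if $d=4$.

**(F4)** The density theorem [TT]. For each gauge $\phi$ there is $c>0$ with the following property. If $\nu$ is a finite measure, $E$ is Borel, and $\liminf_{r\to0}\nu(B(x,r))/\phi(r)\le\ell$ for all $x\in E$, then $\mathcal P^\phi(E)\ge c\,\nu(E)/\ell$.

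**A common geometry.** If $d=4$, put
$$\|z\|=|z|,\qquad D=\{0<\|z\|<1\},\qquad \mathsf g(z)=\frac1{2\pi^2|z|^2}.$$
If $d=2$, we use space-time points $z=(s,x)\in\mathbb R\times\mathbb R^2$ and put
$$\|z\|=\max(|s|^{1/2},|x|),\qquad D=\{s>0,\ \|z\|<1\},\qquad \mathsf g(z)=\frac{e^{-|x|^2/2s}}{2\pi s}\mathbf 1_{s>0}.$$
Under the dilations that scale $\|\cdot\|$, volume has degree $4$ and $\mathsf g$ has degree $-2$ in both cases. Since $\mathsf g$ is smooth away from the origin,
$$0\le\mathsf g(z)\le C\|z\|^{-2},\qquad |\mathsf g(z-y)-\mathsf g(z)|\le C\|y\|\,\|z\|^{-3}\quad\text{if }\|y\|\le\tfrac12\|z\|.\tag{2.1}$$

We call $t(z)=\log(1/\|z\|)$ the *depth* of $z$. A function $a$ of the depth is identified with the function $a(t(\cdot))$ on $D$. By homogeneity,
$$\int_Da\,\mathsf g^2=2\kappa\int_0^\infty a(t)\,dt,\qquad\text{where }\kappa=\frac1{4\pi}\text{ if }d=2\text{ and }\kappa=\frac1{4\pi^2}\text{ if }d=4.\tag{2.2}$$
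The planar value follows from $\int\mathsf g(s,x)^2dx=1/(4\pi s)$, because the integrals of $\mathsf g^2$ over $\{\varepsilon<\|z\|<1\}$ and $\{\varepsilon^2<s<1\}$ differ by a bounded amount. Note that $c_d=2^{-d}\kappa\,|B(0,1)|$.

Let $\mathsf g_D(z,y)$ be the analogue of $\mathsf g(z-y)$ for Brownian motion killed on leaving the unit ball of $\mathbb R^d$. It is the Dirichlet Green function if $d=4$ and the Dirichlet heat kernel if $d=2$. Decomposing at the exit time gives
$$0\le\mathsf g_D(z,y)\le\mathsf g(z-y),\qquad \mathsf g(z-y)-\mathsf g_D(z,y)\le C\quad\text{if }\min(\|y\|,\|z\|)\le\tfrac12.\tag{2.3}$$
For $F$ on $D$ and $f$ on the unit ball of $\mathbb R^d$, define
$$\mathsf GF(z)=\int_D\mathsf g_D(z,y)F(y)\,dy,\qquad \mathsf G^*F(z)=\int_D\mathsf g_D(y,z)F(y)\,dy,\qquad \mathsf Pf(z)=\int\mathsf g_D(z,y)f(y)\,dy.$$
In the last integral, $\mathbb R^2$ is identified with $\{s=0\}$.

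**Killed clusters.** As in [BHJ], we kill particles on leaving the unit ball. For $z\in D$, let $\mathbf n_z$ describe the measure $\xi$ produced by one killed cluster. If $d=4$, this is its total occupation measure under $\mathbb N_z$. If $d=2$ and $z=(s,x)$, it is its state at time $s$ under $\mathbb N_x$.

For bounded $f\ge0$, the function $v(z)=\mathbf n_z[1-e^{-\xi(f)}]$ solves the log-Laplace equation
$$v=\mathsf Pf-\tfrac12\mathsf G(v^2).\tag{2.4}$$
This is the integral form of $\Delta v=v^2-2f$ when $d=4$, and of the parabolic equation when $d=2$. The moments $u_k(z)=\mathbf n_z[\xi(f)^k]/k!$ satisfy the usual recursion
$$u_1=\mathsf Pf,\qquad u_k=\tfrac12\sum_{l=1}^{k-1}\mathsf G(u_lu_{k-l}).\tag{2.5}$$
By polarisation, (2.5) holds for signed $f$ as well.

**The spine.** The *spine* is $z_u=W_u$ if $d=4$ and $z_u=(u,W_u)$ if $d=2$. We write $\mathbf P_z$ when it starts from $z\in D\cup\{0\}$. Let $\sigma_t$ be its hitting time of depth $t$, with $\sigma_\infty=0$ under $\mathbf P_0$. The Green operator of the spine stopped at $\sigma_0$ is $\mathsf G^*$.

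Given the spine, let $Z$ be the sum of the atoms of a Poisson process with intensity $\mathbf 1_{u<\sigma_0}\,du\,\mathbf n_{z_u}$. Our main object is the density
$$M(t)=\frac{Z(B(0,e^{-t}))}{|B(0,e^{-t})|}.$$

**Lemma 2.1.** *Let $\mathcal A$ be a measurable property of measures that depends only on their restriction to arbitrarily small neighbourhoods of the origin. Then $\mathbf P_0(Z\in\mathcal A)\in\{0,1\}$. If this probability is $1$, then almost surely $Y(x+\cdot)\in\mathcal A$ for $Y$-almost every $x$.*

*Proof.* Construct $Z$ from the clusters in (F3), and fix $0<a<b$. On $[a,b]$, the path $W$ stays at positive distance from $0$. By (F2), only finitely many clusters born in this interval come within half that distance of $0$. By (F1), none of the corresponding $Y^i$ has $0$ in its support. So $\widetilde Z_a$ and $\widetilde Z_b$ agree near $0$.

Now choose rationals $a<\sigma_0<b$ such that $|W|\le1/2$ on $[0,a]$. The killing affects only finitely many clusters born before $a$, and again their supports avoid $0$. Thus $Z$ agrees near $0$ with $\widetilde Z_a$, and hence with $\widetilde Z_{a'}$ for every $a'>0$.

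The measure $\widetilde Z_a$ is determined by the increments of $W$ on $[0,a]$ and by the clusters born in that interval, recentred at their birthplaces. These data are independent over disjoint intervals, so Kolmogorov's zero–one law applies. Finally, the measure $Y'(-W_a+\cdot)$ in (F3) vanishes near $0$, by (F1) and independence. This gives the last claim. ∎

Under $\mathbf P_0$, let $\mathcal F_t$ be generated by the spine up to time $\sigma_t$ and the clusters born before that time. For $0\le t<t'\le\infty$, let $Z^{t,t'}$ be the sum of the clusters born during $[\sigma_{t'},\sigma_t)$, with particles killed on leaving $B(0,e^{-t})$.

**Lemma 2.2.** *The measure $Z^{t,t'}$ is $\mathcal F_t$-measurable and satisfies $Z^{t,t'}\le Z$. Given $\mathcal F_{t'}$, the measure $e^{dt}Z^{t,t'}(e^{-t}\,\cdot)$ has the law of $Z$ under $\mathbf P_z$, for a point $z$ of depth $t'-t$.*

*Proof.* The first two claims hold by construction. For the third, use the strong Markov property of the spine and scaling. Dilating space by $r$ multiplies spine time by $r^2$, the cluster intensity by $r^{-2}$, and the mass of $\xi$ by $r^d$. ∎

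## 3 Solutions of either sign and the Laplace transform

### 3.1 Statement of the result and first consequences

Fix $\Lambda\ge1$ and $n\ge1$. Constants in this section may depend on them. For $\tau\ge\log(2\Lambda)$, a *profile of depth $\tau$* is a probability density on $\mathbb R^d$ that is bounded by $\Lambda e^{d\tau}$ and supported in $B(0,\Lambda e^{-\tau})$.

Let $f=\sum_{l=1}^n\lambda_lf_l$, where $\lambda_l\in\mathbb R$ and $f_l$ is a profile of depth $\tau_l\le T$. For $\zeta\in[0,1]$, let $m_\zeta$ be the solution, vanishing on $[T,\infty)$, of the Riccati equation
$$m_\zeta(t)=\zeta\sum_l\lambda_l\mathbf 1_{t<\tau_l}-\kappa\int_t^\infty m_\zeta^2.\tag{3.1}$$

**Theorem 3.1.** *There is a constant $C_0$ such that the following holds. Let $T,A\ge1$ and $\mu\ge1/T$ satisfy*
$$\eta:=e^{C_0A}\mu^2T\le1.$$
*Suppose that $|\lambda_l|\le\mu$ for each $l$. Suppose also that each $m_\zeta$ is defined on $[0,\infty)$, with $\sup|m_\zeta|\le\mu$ and $\int_0^\infty|m_\zeta|\le A$. Then for every $z\in D\cup\{0\}$,*
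$$\left|\,\mathbf E_z\big[e^{-Z(f)}\big]\exp\Big(2\kappa\int_0^{t(z)}m_1\Big)-1\right|\le\eta.$$

We first derive the two consequences that we need.

**Corollary 3.2 (One scale).** *As $T\to\infty$,*
$$\mathbf E_z\exp\Big(\frac{\theta M(T)}{\kappa T}\Big)=\frac{1+o(1)}{(1-\theta)^2},$$
*uniformly over $z$ with $t(z)\ge T$ and $\theta$ with $(\log T)^{-3}\le1-\theta\le(\log T)^3$.*

*Proof.* Take the uniform density on $B(0,e^{-T})$, with coefficient $\lambda=-\theta/(\kappa T)$. On $[0,T)$,
$$m_\zeta(t)=\frac{\zeta\lambda}{1+\kappa\zeta\lambda(T-t)},\qquad\text{so}\qquad\kappa\int_0^Tm_\zeta=\log(1-\zeta\theta).$$
We may take $\mu=C(\log T)^3/T$ and $A=C\log\log T$. This gives $\eta\le(\log T)^{C}/T$. ∎

**Corollary 3.3 (Increments).** *There is $C$ such that, for all large $T$, all profiles $f_1,f_2$ of depths $\tau_1\le\tau_2\le T$, and all $x\ge0$,*
$$\mathbf P_0\Big(|Z(f_1)-Z(f_2)|\ge Cx\sqrt{T(1+\tau_2-\tau_1)}\Big)\le6e^{-x}.$$

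*Proof.* Put $L=1+\tau_2-\tau_1$ and $f=\lambda(f_2-f_1)$, where $|\lambda|=c/\sqrt{TL}$ and $c$ is small. The explicit solution of (3.1) satisfies $|m_\zeta|\le2|\lambda|$ on $[\tau_1,\tau_2)$.

At $\tau_1$ the two jumps cancel to first order, leaving
$$|m_\zeta(\tau_1-)|\le2\kappa\lambda^2L=2\kappa c^2/T.$$
Hence $|m_\zeta|\le4\kappa c^2/T$ on $[0,\tau_1)$. For $c$ small and $T$ large, Theorem 3.1 applies with $A=1$ and $\mu=\max(2|\lambda|,1/T)$. It gives $\mathbf E_0e^{-Z(f)}\le2e^{2\kappa}\le3$ for both signs of $\lambda$. Markov's inequality concludes the proof. ∎

**Remark 3.4.** Let $\beta$ be a four-dimensional Brownian motion from $0$. For $\lambda_l\ge0$, the quantity $\exp(-2\kappa\int m_1)$ is the expectation of $\exp(-\sum_l\lambda_l\frac\kappa2|\beta_{\tau_l}|^2)$. Theorem 3.1 therefore shows that the finite-dimensional distributions of $(M(Tu)/T)_{u>0}$ under $\mathbf P_0$ converge to those of $\frac\kappa2|\beta|^2$. We will not use this.

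### 3.2 Kernel estimates

For integers $j\ge0$, let $D_j=\{z\in D:j\le t(z)<j+1\}$ and
$$[F]_j=\sup_{z\in D_j}\|z\|^2|F(z)|,\qquad\omega_j=e^{-(j-T)_+}.$$
In statements about $\mathsf G^*$ we also allow $j=\infty$, with $D_\infty=\{0\}$.

**Lemma 3.5.** *There is a constant $C_1$ such that*
$$[\mathsf G(FF')]_j\le C_1\sum_ie^{-2(j-i)_+}[F]_i[F']_i\le C_1\omega_j\sum_i\frac{[F]_i[F']_i}{\omega_i},\tag{3.2}$$
$$\sup_{D_j}|\mathsf G^*(FF')|\le C_1\sum_ie^{-2(i-j)_+}[F]_i\sup_{D_i}|F'|.\tag{3.3}$$
*If $a$ is a function of the depth that vanishes on $[T,\infty)$, then*
$$\Big[\mathsf G(a\mathsf g^2)-2\kappa\,\mathsf g\int_{t(\cdot)}^\infty a\Big]_j\le C\omega_j\sup|a|+Ce^{-2j}\int_0^\infty|a|,\tag{3.4}$$
$$\Big|\mathsf G^*(a\mathsf g)(z)-2\kappa\int_0^{t(z)}a\Big|\le C\sup|a|.\tag{3.5}$$
*If $f$ is a profile of depth $\tau$, then*
$$[\mathsf Pf-\mathsf g\mathbf 1_{t(\cdot)<\tau}]_j\le C(e^{-|j-\tau|}+e^{-2j}).\tag{3.6}$$

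*Proof.* Let $z\in D_j$. Treating the cases $|i-j|\le1$ and $|i-j|\ge2$ separately gives
$$\int_{D_i}\|z-y\|^{-2}\,dy\le Ce^{-4i+2\min(i,j)}.$$
With (2.1) and (2.3), this proves (3.3) and the first inequality in (3.2). The second follows from $e^{-2(j-i)_+}\le\omega_j/\omega_i$.

For (3.4), use (2.2) to write the subtracted term as $\mathsf g(z)\int_{\{t(y)>t(z)\}}a\mathsf g^2$. On the shells $D_i$ with $i\ge j+2$,
$$|\mathsf g_D(z,y)-\mathsf g(z)|\le C(\|y\|\,\|z\|^{-3}+1).$$
These shells contribute only if $j\le T$, and then at most $C\sup|a|+Ce^{-2j}\int|a|$. On the shells with $i\le j+1$, we bound the two terms separately. By (3.2) and (2.2), each contributes at most $C\omega_j\sup|a|$.

For (3.5), the subtracted term is $\int_{\{t(y)<t(z)\}}a\mathsf g^2$. On the shells with $i\le j-2$,
$$|\mathsf g_D(y,z)-\mathsf g(y)|\le C(\|z\|\,\|y\|^{-3}+1).$$
Shell $i$ therefore contributes at most $C(e^{-(j-i)}+e^{-2i})\sup|a|$, which is summable. The other shells contribute at most $C\sup|a|$, by (3.3) and (2.2).

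For (3.6), suppose first that $\|z\|\ge2\Lambda e^{-\tau}$. Then (2.1) and (2.3) give $|\mathsf Pf(z)-\mathsf g(z)|\le C(e^{-\tau}\|z\|^{-3}+1)$. For the remaining $z$, both $\mathsf Pf(z)$ and $\mathsf g(z)\mathbf 1_{t(z)<\tau}$ are at most $Ce^{2\tau}$. ∎

### 3.3 A Grönwall-type lemma and uniqueness

Set $C_2=16C_1$ and $c_0=1/(32C_1)$.

**Lemma 3.6.** *Let $(b_i)_{i\ge0}$ be summable, with $0\le b_i\le c_0$. Define*
$$H_j=\omega_j\exp\Big(C_2\sum_{i\ge j}b_i\Big),\qquad H_j^*=\exp\Big(C_2\sum_{i\le j}b_i\Big).$$
*Then*
$$C_1\sum_ie^{-2(j-i)_+}b_iH_i\le\tfrac14H_j,\qquad C_1\sum_ie^{-2(i-j)_+}b_iH_i^*\le\tfrac14H^*_j.$$

*Proof.* Write $H_i=\omega_ik_i$. Since $C_2b_i\le1/2$, we have $k_i-k_{i+1}\ge\frac12C_2b_ik_i$. As $\omega$ is nonincreasing, telescoping gives $\sum_{i\ge j}b_iH_i\le2H_j/C_2$.

For $i<j$ we have $H_i\le e^{3(j-i)/2}H_j$, so these terms sum to at most $2c_0H_j$. The first bound follows because $C_1(2/C_2+2c_0)\le1/4$. The second is proved in the same way, with the order of the indices reversed. ∎

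Let $\mathcal B$ be the Banach space of measurable functions on $D$ with norm $\sup_j[F]_j/\omega_j$. Since $\sum_j\omega_j\le CT$, (3.2) shows that $(F,F')\mapsto\mathsf G(FF')$ is a bounded bilinear map on $\mathcal B$. By (3.6), $\mathsf Pf$ and $\mathsf P|f|$ belong to $\mathcal B$. Consider the open set
$$\mathcal O=\{v\in\mathcal B:\sup_j[v]_j<c_0\}.$$

**Lemma 3.7 (Uniqueness of small solutions).** *For $v\in\mathcal O$, the operator $F\mapsto F+\mathsf G(vF)$ is invertible on $\mathcal B$. Equation (2.4) has at most one solution in $\mathcal O$.*

*Proof.* Apply Lemma 3.6 with $b_i=[v]_i$. The map $F\mapsto\mathsf G(vF)$ has norm at most $1/4$ for the equivalent norm $\sup_j[F]_j/H_j$, which proves invertibility. If $v,v'\in\mathcal O$ both solve (2.4), then $v-v'$ lies in the kernel of the operator associated with $(v+v')/2\in\mathcal O$. So $v=v'$. ∎

### 3.4 Proof of Theorem 3.1

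Write $\delta=\mu^2T$, so that $\mu\le\delta\le e^{-C_0A}$. The constants $C$ below do not depend on $C_0$, which we take large enough at the end.

**Step 1: constructing a solution.** Write $m=m_1$. Its total variation is at most $n\mu+\kappa\delta$, so
$$\sum_j[m\mathsf g]_j\le C\sum_j\sup_{[j,j+1)}|m|\le CA.$$
Define
$$u=\mathsf Pf-\tfrac12\mathsf G(m^2\mathsf g^2),\qquad\mathcal E=u-m\mathsf g,\qquad\chi_j=e^{-j}+\sum_le^{-|j-\tau_l|}.$$
Note that $\chi_j\le C\omega_j$ and $\sum_j\chi_j\le C$. By (3.1), (3.4) and (3.6), and since $\int m^2\le\mu A$,
$$[\mathcal E]_j\le CA(\mu\chi_j+\mu^2\omega_j).$$
The sequence $b_j=[m\mathsf g]_j+[\mathcal E]_j$ therefore satisfies
$$b_j\le CA\mu\,\omega_j\le c_0,\qquad\sum_jb_j\le CA.$$
Let $H$ be the corresponding weight from Lemma 3.6, so that $\omega_j\le H_j\le e^{CA}\omega_j$. Write $\|q\|_H=\sup_j[q]_j/H_j$.

The function $v=u+q$ solves (2.4) if and only if
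$$q=-\tfrac12\mathsf G\big(\mathcal E(u+m\mathsf g)\big)-\mathsf G(uq)-\tfrac12\mathsf G(q^2).\tag{3.7}$$
By (3.2), the first term on the right has norm at most
$$C\sum_i\frac{b_i[\mathcal E]_i}{\omega_i}\le CA\sum_i\big(A\mu^2\chi_i+\mu^2b_i\big)\le CA^2\mu^2=:R.$$
Lemma 3.6 and (3.2) give
$$\|\mathsf G(uq)\|_H\le\tfrac14\|q\|_H,\qquad\|\mathsf G(qq')\|_H\le e^{CA}T\,\|q\|_H\|q'\|_H.$$
For $C_0$ large we have $e^{CA}TR\le1/4$. The right side of (3.7) then maps the ball $\{\|q\|_H\le2R\}$ to itself, with Lipschitz constant at most $3/4$. Its fixed point yields a solution $v=m\mathsf g+\rho$ of (2.4), where $\rho=\mathcal E+q$, such that
$$\sum_j[\rho]_j\le e^{CA}\delta,\qquad\sum_j[v]_j\le CA,\qquad v\in\mathcal O.\tag{3.8}$$
The same construction for $\zeta f$ gives a solution $v_\zeta\in\mathcal O$ for every $\zeta\in[0,1]$.

**Step 2: the probabilistic representation.** We claim that
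$$v(z)=\mathbf n_z[1-e^{-\xi(f)}]\qquad\text{for all }z\in D.\tag{3.9}$$
The argument is modelled on [BHJ, Section 3].

By Lemma 3.7 and the analytic implicit function theorem, each $v_{\zeta_0}$ lies on a local analytic branch of solutions in $\mathcal O$. By uniqueness, this branch is $\zeta\mapsto v_\zeta$. Thus $\zeta\mapsto v_\zeta(z)$ is real-analytic on $[0,1]$.

Since the bilinear map in (2.5) is bounded on $\mathcal B$, the norms of the $u_k$ grow at most exponentially, both for $f$ and for $|f|$. For small $\zeta$, it follows that
$$\mathbf n_z[1-e^{-\zeta\xi(f)}]=-\sum_{k\ge1}(-\zeta)^ku_k(z),$$
with absolute convergence. This series lies in $\mathcal O$ and solves (2.4) for $\zeta f$, so it equals $v_\zeta$.

Separating the positive and negative parts of $\xi(f)$, we obtain for small $\zeta>0$ that
$$\sum_{k\ge1}\frac{\zeta^k}{k!}\,\mathbf n_z\big[\xi(f)_-^k\big]=\mathbf n_z\big[1-e^{-\zeta\xi(f)_+}\big]-v_\zeta(z).\tag{3.10}$$
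The right side is real-analytic at each point of $(0,1]$. The left side is a power series with nonnegative coefficients. By Pringsheim's theorem, its radius of convergence is a singular point, and must therefore exceed $1$. Hence (3.10) holds at $\zeta=1$, which proves (3.9).

The identity (3.10) also gives $\mathbf n_z|1-e^{-\xi(f)}|\le2\mathsf P|f|(z)+|v(z)|$. This bound is integrable along the spine, by (3.3). The exponential formula for Poisson processes now yields
$$\Phi(z):=\mathbf E_z\big[e^{-Z(f)}\big]=\mathbf E_z\exp\Big(-\int_0^{\sigma_0}v(z_u)\,du\Big).$$

**Step 3: averaging over the spine.** Let $\mathcal KF=\mathsf G^*(vF)$. Apply (3.3) and Lemma 3.6 with $b_i=[v]_i$. By (3.8), every bounded $F$ satisfies
$$\sup|\mathcal K^kF|\le4^{-k}e^{CA}\sup|F|,$$
and the same bound holds with $|v|$ in place of $v$. By the Markov property, $\mathcal K^k1(z)$ is the $k$th moment of $\int_0^{\sigma_0}v(z_u)\,du$ divided by $k!$. Consequently
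$$\Phi=\sum_{k\ge0}(-\mathcal K)^k1=(I+\mathcal K)^{-1}1,$$
and $(I+\mathcal K)^{-1}$ has norm at most $e^{CA}$ on bounded functions.

Now let $\widetilde\Phi(t)=\exp(-2\kappa\int_0^tm)$. It takes values in $[e^{-2\kappa A},e^{2\kappa A}]$ and satisfies $\widetilde\Phi(t)-1=-2\kappa\int_0^tm\widetilde\Phi$. Therefore
$$(I+\mathcal K)\widetilde\Phi-1=\Big(\mathsf G^*(m\widetilde\Phi\mathsf g)-2\kappa\int_0^{t(\cdot)}m\widetilde\Phi\Big)+\mathsf G^*(\rho\widetilde\Phi).$$
By (3.5), (3.3) and (3.8), the right side is bounded in absolute value by $e^{CA}\delta$. Applying $(I+\mathcal K)^{-1}$ gives $\sup|\Phi-\widetilde\Phi|\le e^{CA}\delta$, with a larger $C$. Dividing by $\widetilde\Phi$ and choosing $C_0$ large enough completes the proof. ∎

## 4 The packing measure (proof of Theorem 1.1)

### 4.1 The convergent case

The integral converges exactly when $\sum_k\psi(2^k)<\infty$. Assume this, and let $K_\delta=K\cap\{\delta\le|x|\le1/\delta\}$. Let $V_k$ be the volume of the $e^{-2^k}$-neighbourhood of $K_\delta$. By (F1), $\mathbb EV_k\le C2^{-k}$ for large $k$. Hence, almost surely,
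$$\sum_k2^k\psi(2^k)V_k<\infty.$$

Consider any family of disjoint balls centred in $K_\delta$. Those with $\log(1/2r_i)\in[2^k,2^{k+1})$ lie in the neighbourhood above, so they satisfy
$$\sum\phi(2r_i)\le C2^k\psi(2^k)V_k.$$
The premeasure of $K_\delta$ is thus bounded by every tail of a convergent series, and vanishes. Since $K$ is covered by $\{0\}$ and countably many sets $K_\delta$, we get $\mathcal P^\phi(K)=0$. By (F4), the lower density in Theorem 1.3(1) is then infinite $Y$-almost everywhere.

### 4.2 The divergent case

**Proposition 4.1.** *If $\sum_k\psi(2^k)=\infty$, then $\mathbf P_0$-almost surely*
$$\liminf_{t\to\infty}\frac{M(t)}{t\psi(t)}=0.$$

By Lemma 2.1, the proposition shows that the lower density in Theorem 1.3(1) vanishes $Y$-almost everywhere. Then (F4) gives $\mathcal P^\phi(K)=\infty$ whenever $Y\ne0$. It therefore completes the proofs of Theorem 1.1 and Theorem 1.3(1).

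*Proof of Proposition 4.1.* Put
$$\varepsilon_k=\psi(2^k)\Big/\sum_{i\le k}\psi(2^i),$$
where the sum starts at any index for which $\psi$ is defined. Then $\varepsilon_k\le1$ and $\varepsilon_k=o(\psi(2^k))$. By the Abel–Dini theorem, $\sum\varepsilon_k=\infty$. We keep only those large $k$ for which $\varepsilon_k\ge k^{-2}$. The sum over these indices still diverges.

For each such $k$, let
$$\lambda_k=\frac1{\varepsilon_k2^k},\qquad\mathcal T_k=\Big\{2^{k-1}+\frac i{\lambda_k}:\ i\in\mathbb Z,\ 0\le i<\frac1{4\varepsilon_k}\Big\}.$$
The set $\mathcal T_k$ lies in $[2^{k-1},\frac34 2^k]$ and has of order $1/\varepsilon_k$ elements. For $t\in\mathcal T_k$, let $E_t=\{\lambda_kM(t)\le R\}$, where $R$ is a large constant.

**One-point estimate.** We have $1/(2\varepsilon_k)\le\lambda_kt\le1/\varepsilon_k\le k^2$. By Corollary 3.2, both $\mathbf E_0e^{-\lambda_kM(t)}$ and $\mathbf E_0e^{-\lambda_kM(t)/2}$ are of order $\varepsilon_k^2$. For $R$ large enough, it follows that
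$$c\varepsilon_k^2\le\mathbf E_0e^{-\lambda_kM(t)}-e^{-R/2}\,\mathbf E_0e^{-\lambda_kM(t)/2}\le\mathbf P_0(E_t)\le e^R\,\mathbf E_0e^{-\lambda_kM(t)}\le C\varepsilon_k^2.\tag{4.1}$$

**Two-point estimate.** Let $t<t'$, with $t\in\mathcal T_k$ and $t'\in\mathcal T_{k'}$. Bound $M(t')$ from below using $Z^{t,\infty}$, which is $\mathcal F_t$-measurable. Bound $M(t)$ from below using $Z^{0,t}$. By Markov's inequality and Lemma 2.2,
$$\mathbf P_0(E_t\cap E_{t'})\le e^{2R}\;\mathbf E_0\big[e^{-\lambda_{k'}M(t'-t)}\big]\sup_{t(z)=t}\mathbf E_z\big[e^{-\lambda_kM(t)}\big].$$
We have $t'-t\ge2^{k'}/(8k'^2)$ and $\lambda_{k'}(t'-t)\le k'^2$, so Corollary 3.2 applies to both factors. It gives
$$\mathbf P_0(E_t\cap E_{t'})\le\frac{C\varepsilon_k^2}{(1+\lambda_{k'}(t'-t))^2}.\tag{4.2}$$

If $k<k'$, then $t'-t\ge2^{k'}/8$, and (4.2) is at most $C\varepsilon_k^2\varepsilon_{k'}^2$. If $k=k'$, then $\lambda_k(t'-t)$ is a positive integer, and the sum of (4.2) over $t'\in\mathcal T_k$ is at most $C\varepsilon_k^2$.

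**Completing the proof.** Let $N_l$ count the events $E_t$ that occur with $t\in\bigcup_{k\le l}\mathcal T_k$. By (4.1), $\mathbf E_0N_l$ is of the order of the sum of the retained $\varepsilon_k$ with $k\le l$, and so tends to infinity. By (4.1) and (4.2),
$$\mathbf E_0N_l^2\le C\,\mathbf E_0N_l+C(\mathbf E_0N_l)^2.$$
The Kochen–Stone lemma [KS] states that infinitely many of the events then occur with probability at least $\limsup_l(\mathbf E_0N_l)^2/\mathbf E_0N_l^2$, which is positive.

On $E_t$ we have $M(t)\le2Rt\varepsilon_k=o(t\psi(t))$, because $\psi$ is nonincreasing. The lower limit in the proposition is thus zero with positive probability. By Lemma 2.1, it is zero almost surely. ∎

## 5 The Hausdorff measure (proof of Theorem 1.2)

### 5.1 A Tauberian step

The next lemma follows the tilting argument behind the finitary Tauberian theorem of [BHJ].

**Lemma 5.1.** *For each $\varepsilon>0$ there is $x_0$ such that*
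$$\mathbf P_z\big(M(T)\ge\kappa Tx\big)\ge e^{-(1+\varepsilon)x}$$
*whenever $x_0\le x\le\log T$ and $t(z)\ge T$.*

*Proof.* It suffices to prove the bound eventually along every sequence of admissible triples $(x,T,z)$ with $x\to\infty$. Put $\overline M=M(T)/(\kappa T)$ and $\theta=1-1/x$. Let $\mathbf Q$ be the probability measure with density proportional to $e^{\theta\overline M}$ with respect to $\mathbf P_z$. By Corollary 3.2,
$$\mathbf E_{\mathbf Q}\,e^{u\overline M/x}\to(1-u)^{-2}\qquad\text{for }|u|\le1/2.$$
So under $\mathbf Q$, the variable $\overline M/x$ converges in law to the density $ye^{-y}$. In particular, $\mathbf Q(x\le\overline M\le(1+\varepsilon)x)$ is eventually bounded below by a positive constant. Undoing the tilt gives
$$\mathbf P_z(\overline M\ge x)\ge c\,\mathbf E_z\big[e^{\theta\overline M}\big]\,e^{-(1+\varepsilon)x}\ge c'x^2e^{-(1+\varepsilon)x},$$
which proves the claim. ∎

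### 5.2 The law of the iterated logarithm

**Proposition 5.2.** *The following hold $\mathbf P_0$-almost surely, with $j$ ranging over the integers. First,*
$$\limsup_{j\to\infty}\frac{M(j)}{\kappa j\log\log j}=1.\tag{5.1}$$
*Second, for every nonempty finite union $V$ of closed dyadic cubes,*
$$\frac{Z(e^{-j}V)}{|e^{-j}V|}-M(j)=O(\sqrt j\log j).\tag{5.2}$$

*Proof.* For (5.2), the uniform densities on $e^{-j}V$ and $B(0,e^{-j})$ are both profiles of depth $j$, for some $\Lambda$ depending on $V$. Apply Corollary 3.3 with $T=j$ and $x=2\log j$, and use the Borel–Cantelli lemma. There are only countably many sets $V$.

**Upper bound in (5.1).** Fix a small $\varepsilon>0$ and let $T_k=\lceil(1+\varepsilon)^k\rceil$. Corollary 3.2 with $\theta=1-\varepsilon$ gives
$$\mathbf P_0\big(M(T_k)\ge(1+3\varepsilon)\kappa T_k\log k\big)\le C_\varepsilon\,k^{-(1-\varepsilon)(1+3\varepsilon)},$$
which is summable.

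We treat the intermediate integers by chaining. Let $2^P$ be the least power of two that is at least $T_k-T_{k-1}$. For large $k$, we have $2^P\le4\varepsilon T_k$. Every integer $j\in[T_{k-1},T_k]$ can be reached from $T_k$ by at most one step of each length $2^{P-p}$, for $0\le p\le P$. There are at most $2^p$ possible steps of length $2^{P-p}$.

By Corollary 3.3, the increment of $M$ over one such step exceeds
$$C\sqrt{T_k2^{P-p}}\,(2\log k+p)$$
in absolute value with probability at most $6k^{-2}e^{-p}$. Summing over steps, over $p$ and over $k$ gives a finite total. Almost surely, for all large $k$,
$$\max_{T_{k-1}\le j\le T_k}|M(j)-M(T_k)|\le C\sqrt\varepsilon\,T_k\log k,$$
with $C$ independent of $\varepsilon$. Since $T_k\le(1+2\varepsilon)j$ and $\log k\sim\log\log j$ on this interval, letting $\varepsilon\to0$ proves the upper bound.

**Lower bound in (5.1).** Fix a large integer $Q$, and now let $T_k=Q^k$. Let $E_k$ be the event that the average density of $Z^{T_{k-1},T_k}$ in $B(0,e^{-T_k})$ is at least
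$$(1-\varepsilon)\,\kappa\,(T_k-T_{k-1})\log k.$$
By Lemmas 2.2 and 5.1, for large $k$,
$$\mathbf P_0(E_k\mid\mathcal F_{T_k})\ge k^{-(1-\varepsilon^2)}.$$
The events $E_{k'}$ with $k'>k$ are $\mathcal F_{T_k}$-measurable. Successive conditioning therefore gives, for large $l$,
$$\mathbf P_0\Big(\bigcap_{k=l}^{l'}E_k^c\Big)\le\prod_{k=l}^{l'}\big(1-k^{-(1-\varepsilon^2)}\big)\longrightarrow0\qquad\text{as }l'\to\infty.$$
So infinitely many $E_k$ occur. As $Z\ge Z^{T_{k-1},T_k}$, the upper limit in (5.1) is at least $(1-\varepsilon)(1-1/Q)$. Let $\varepsilon\to0$ and $Q\to\infty$. ∎

*Proof of Theorem 1.3(2).* By Lemma 2.1, it suffices to derive the statement at the origin from (5.1) and (5.2). Recall that $c_d=2^{-d}\kappa|B(0,1)|$. The lower bound in (5.1) then gives
$$\limsup_{r\to0}\frac{Z(B(0,r))}{h(2r)}\ge c_d.$$

For the upper bound, let $U$ contain $0$ and have diameter $r\in(e^{-j-1},e^{-j}]$. Let $V$ be the union of the closed dyadic cubes of side $2^{-p}$ that meet $e^jU$. Given $\varepsilon>0$, fix $p$ so large that $\operatorname{diam}V\le(1+\varepsilon)e^jr$ always holds. Only finitely many sets $V$ can then arise.

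The isodiametric inequality gives $|e^{-j}V|\le|B(0,1)|\,((1+\varepsilon)r/2)^d$. By (5.1) and (5.2), uniformly in $U$,
$$Z(U)\le|e^{-j}V|\,\big(M(j)+o(j)\big)\le\big((1+\varepsilon)^d+o(1)\big)\,c_d\,h(r).$$
Since $\varepsilon$ is arbitrary, the proof is complete. ∎

### 5.3 Identifying the constant

*Proof of Theorem 1.2.* By [LGP] and [LG2], there is a deterministic $c_*\in(0,\infty)$ such that almost surely $Y=c_*\mathcal H^h(\cdot\cap K)$. Fix a realisation with $Y\ne0$, so that $0<\mathcal H^h(K)<\infty$. Let $E\subset K$ be a Borel set of full $Y$-measure on which Theorem 1.3(2) holds. Fix $\varepsilon\in(0,c_d)$.

Let $E_\delta$ consist of those $x\in E$ such that $Y(U)\le(c_d+\varepsilon)h(\operatorname{diam}U)$ for every closed $U\ni x$ of diameter at most $\delta$. Take any cover of $K$ by such small closed sets, and sum this inequality over the members that meet $E_\delta$. This shows that the outer $Y$-measure of $E_\delta$ is at most $(c_d+\varepsilon)\mathcal H^h(K)$. Since $E_\delta\uparrow E$ as $\delta\downarrow0$, we obtain $c_*\le c_d+\varepsilon$.

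Conversely, every point of $E$ is the centre of arbitrarily small balls $B$ with $Y(B)\ge(c_d-\varepsilon)h(\operatorname{diam}B)$. By the Vitali covering theorem for Radon measures [Ma, Theorem 2.8], for each $\delta>0$ there are disjoint balls $B_i$ of this kind, of diameter at most $\delta$, that cover $Y$-almost all of $E$. The uncovered part of $K$ is $Y$-null, and hence $\mathcal H^h$-null. Moreover,
$$\sum_ih(\operatorname{diam}B_i)\le\frac{Y(K)}{c_d-\varepsilon}.$$
Letting $\delta\to0$ gives $\mathcal H^h(K)\le Y(K)/(c_d-\varepsilon)$, that is, $c_*\ge c_d-\varepsilon$. Since $\varepsilon$ is arbitrary, $c_*=c_d$. ∎
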